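\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\fg{\mathfrak g}
\def\fk{\mathfrak k}
\def\fp{\mathfrak p}
\def\fa{\mathfrak a}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\ft{\mathfrak t}
\def\fh{\mathfrak h}
\def\nb{\overline{\mathfrak n}}
\def\bb{\overline{\mathfrak b}}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\K{\mathbb K}
\def\cR{\mathcal R}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Resonances of Weyl Chamber Flows]{The Band Structure and the Weyl Law for Resonances of Weyl Chamber Flows}
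\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37C30, Secondary: 22E46, 43A85}

\begin{abstract}
Let $Y=\Gamma\backslash G/K$ be a compact locally symmetric space of noncompact type, of dimension $d$ and of any rank. A Ruelle--Taylor resonance is a joint eigenvalue of the Weyl chamber flow on $\Gamma\backslash G/M$, acting on distributions whose wave front set is conormal to the weak unstable foliation. We determine the band structure of these resonances, with multiplicities, which answers a problem of Hilgert. We prove that every band obeys a Weyl law with remainder $O(t^{d-1})$; in higher rank only a lower bound for the first band was known. We also bound the size of the Jordan blocks, and show that the bound is attained for $SL(n,\mathbb R)$.
\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

The subject of this paper is the resonance spectrum of the Weyl chamber flow over a compact locally symmetric space. Let $G$ be a connected noncompact linear semisimple Lie group, with Cartan involution $\theta$, Cartan decomposition $\fg=\fk+\fp$ and Iwasawa decomposition $G=KAN$. We write $M$ for the centralizer of $A$ in $K$, $\Sigma$ for the restricted roots, $m_\alpha$ for their multiplicities and $W$ for the Weyl group. The choice of $N$ determines the positive roots $\Sigma^+$, the chamber $\fa^+$, and $\rho=\frac12\sum_{\Sigma^+}m_\alpha\alpha$. Put $\overline N=\theta N$, $\bb=\fm+\fa+\nb$, $l=\dim\fa$ and $d=\dim\fp$. The Killing form identifies $\fa^*$ with $\fa\subset\fp$ and fixes the metric on $\fp$ and on $G/K$. A subscript $c$ denotes complexification, and $k\cdot X$ stands for $\operatorname{Ad}(k)X$.

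Let $L$ be the set of sums of positive restricted roots, including $0$. For $\mu\in L$, the weight space $S(\fn)_\mu$ of the complex symmetric algebra of $\fn$ is an $M$-module. Its dimension $\mathcal P(\mu)$ is given by
$$
\sum_{\mu\in L}\mathcal P(\mu)\,e^\mu=\prod_{\alpha\in\Sigma^+}(1-e^\alpha)^{-m_\alpha}.
$$

Fix a torsion-free cocompact lattice $\Gamma\subset G$ and let $Y=\Gamma\backslash G/K$. The {\it Weyl chamber flow} is the right action of $A$ on $\Gamma\backslash G/M$. (It is unchanged on passing to the adjoint group, so the linearity of $G$ does not restrict the flows considered.) Let $\fg$ act on $\mathcal D'(\Gamma\backslash G)$ by left invariant vector fields. For $\lambda\in\fa_c^*$, let $\cR_\lambda$ be the space of $M$-finite distributions $u$ on $\Gamma\backslash G$ whose wave front set annihilates $\bb$ and which satisfy, for some $j$,
\begin{equation}\label{E:def}
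(H+\lambda(H))^j\,u=0\qquad(H\in\fa).
\end{equation}
For an irreducible representation $(\delta,V_\delta)$ of $M$ we put
$$
\Res_\delta(\lambda)=(\cR_\lambda\otimes V_\delta)^M,\qquad n_\delta(\lambda)=\dim\Res_\delta(\lambda).
$$
The elements of $\Res_\delta(\lambda)$ are the {\it generalized resonant states} in the vector bundle over $\Gamma\backslash G/M$ defined by $\delta$. Those for which $j=1$ suffices are the {\it resonant states}, and those killed by $\nb$ form the {\it first band} $\Res^0_\delta(\lambda)$. If $n_\delta(\lambda)\neq0$, then $\lambda$ is a {\it Ruelle--Taylor resonance}. The scalar case is that of trivial $\delta$. These resonances were introduced by Guedes Bonthonneau, Guillarmou, Hilgert and Weich \cite{GGHW}. They proved that the resonances form a discrete set, and their Theorems 1 and 4, applied to the bundles above, give
\begin{equation}\label{E:cone}
\cR_\lambda=0\quad\text{unless}\quad\re\lambda\leq0\ \text{on}\ \fa^+.
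\end{equation}

In rank one the flow is the geodesic flow. For real hyperbolic manifolds, Dyatlov, Faure and Guillarmou \cite{DFG} showed that, away from a discrete exceptional set, the resonances fall into bands given by the Laplace spectra on trace-free, divergence-free symmetric tensors. For surfaces the first band appears already in \cite{FF}. For the other rank one spaces, the first band is studied in \cite{GHW}, \cite{KW} and \cite{AH}, and K\"uster and Weich \cite{KW} proved that the nonreal resonances lie on equally spaced vertical lines.

Much less is known in higher rank. Hilgert, Weich and Wolf \cite{HWW} identified the scalar first band resonant states, outside an exceptional set, with joint eigenfunctions on $Y$. From \cite{DKV} they deduced a lower bound of Weyl type for the number of resonances on $-\rho+i\fa^*$. They left the higher bands open, pointing out that the method of \cite{DFG} depends on $N$ being abelian. A precise description of the band structure along the lines of \cite{DFG} is Problem 6.8 in Hilgert's survey \cite{Hi}.

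We give this description for every $G$ and every $\delta$ in Theorem \ref{T:bands}. The bands are indexed by $L$, and the band $\mu$ is attached to the plane $-\rho-\mu+i\fa^*$. Theorem \ref{T:weyl} is a Weyl law in which this band has $\mathcal P(\mu)$ times the density of the first. In particular, the lower bound of \cite{HWW} is an asymptotic equality. Section 6 treats the exceptional parameters, where the multiplicities are expressed by Euler characteristics and Jordan blocks can occur.

We shall need the roots of $\fg_c$. Let $\ft$ be maximal abelian in $\fm$, let $\fh=i\ft+\fa$, and let $\Delta\subset\fh^*$ be the root system of $(\fg_c,\fh_c)$, with Weyl group $W_c$. We regard $\fa^*$ and $(i\ft)^*$ as orthogonal subspaces of $\fh^*$, and we write $\beta^\vee=2\beta/\la\beta,\beta\ra$. The roots vanishing on $\fa$ form the root system $\Delta_\fm$ of $\fm$. Choose positive roots $\Delta^+$ compatible with $\Sigma^+$; their half sum is $\rho_\fg=\rho_\fm+\rho$. Since $G$ is linear, $M$ is generated by its identity component and a central subgroup of $M$ contained in $\exp i\fa$ (\cite{Kn2}, Theorem 7.53). Hence each $\sigma\in\widehat M$ is irreducible under $\fm$. We let $\xi_\sigma$ be its highest weight and put $\Lambda_\sigma=\xi_\sigma+\rho_\fm$. The following lemma is well known.

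\begin{lemma}\label{L:weyl}
Let $\eta\in\fa^*$ and $x\in W_c$, and suppose that $x\eta\in\fa^*$. Then $x\eta\in W\eta$. If $\eta$ is regular, then $x$ preserves $\fa^*$ and acts on it as an element of $W$.
\end{lemma}

\begin{proof}
Every element of $W$ has a representative in $K$ which normalizes $\ft$, and so is the restriction of an element of $W_c$. We may therefore assume that $\eta$ and $x\eta$ are dominant for $\Sigma^+$. They are then dominant for $\Delta^+$, so $x\eta=\eta$, and $x$ is a product of reflections in roots orthogonal to $\eta$. For regular $\eta$ these roots lie in $\Delta_\fm$.
\end{proof}

If $E$ is a finite-dimensional $MA$-module, let $I(E)$ be the $(\fg,K)$-module of right $K$-finite functions $f:G\to E$ such that $f(\overline nmag)=a^{-\rho}\,ma\cdot f(g)$. For $E=V_\sigma\otimes\C_\nu$ this is the principal series $I(\sigma,\nu)$. It has infinitesimal character $\Lambda_\sigma+\nu$ and Hermitian dual $I(\sigma,-\overline\nu)$. For any Harish-Chandra module $V$ we have
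\begin{equation}\label{E:frob}
\Hom_{\fg,K}(V,I(\sigma,\nu))=\Hom_{\fa,M}(V/\nb V,\,V_\sigma\otimes\C_{\nu-\rho}),
\end{equation}
and an irreducible $V$ embeds in some $I(\sigma,\nu)$ (\cite{Wa}, \S3.8). We use two irreducibility theorems. By Bruhat's theorem (see \cite{Kn}), $I(\sigma,i\eta)$ is irreducible for regular $\eta\in\fa^*$, and two such modules are equivalent exactly when their parameters $(\sigma,\eta)$ are $W$-conjugate. By Speh and Vogan (\cite{SV}, Theorem 1.1), $I(\sigma,\nu)$ is irreducible if $\la\Lambda_\sigma+\nu,\beta^\vee\ra\notin\Z$ for all $\beta\in\Delta\setminus\Delta_\fm$.

Finally, we write $L^2(\Gamma\backslash G)=\bigoplus m_\Gamma(\pi)\,\pi$, and we let $V_\pi$ be the Harish-Chandra module of $\pi$. We put $m_\Gamma(\sigma,\nu)=m_\Gamma(\pi)$ if $I(\sigma,\nu)\cong V_\pi$ for an irreducible unitary $\pi$, and $m_\Gamma(\sigma,\nu)=0$ otherwise.

\section{The Space of Resonant States}

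In this section we consider all resonances and all bundles together, by forming $\cR=\bigoplus_\lambda\cR_\lambda$. Differentiation does not enlarge wave front sets, so $\cR$ is a $(\fg,M)$-module, with $\fg_\alpha\cR_\lambda\subset\cR_{\lambda-\alpha}$. In keeping with \eqref{E:def}, for any $\fa$-module $J$ we let $J_\lambda$ denote the generalized eigenspace with eigenvalue $-\lambda$.

The {\it Jacquet module} of a Harish-Chandra module $V$ is the $(\fg,M)$-module
$$
J(V)=\bigcup_{k\geq1}(V/\nb^kV)^*\subset V^*.
$$
We recall Casselman's results about it (\cite{Wa}, \S\S3.7, 4.1 and Chapter 11, and \cite{Ca}). Each $V/\nb^kV$ has finite dimension, and the functor $J$ is exact. We have $J(V)=\bigoplus J(V)_\lambda$, where the summands are finite-dimensional and vanish outside finitely many translates of $-L$. Lastly, every element of $J(V_\pi)$ extends continuously to the smooth vectors of $\pi$.

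\begin{proposition}\label{P:jacquet}
Restriction of distributions gives an isomorphism of $(\fg,M)$-modules
$$
\cR\cong\bigoplus_\pi J(V_\pi)^{\oplus m_\Gamma(\pi)}.
$$
\end{proposition}

\begin{proof}
Let $u\in\cR_\lambda$. By \eqref{E:cone}, $\nb^ku=0$ for large $k$. So the restriction of $u$ to each copy of $V_\pi$ lies in $J(V_\pi)$, and $E=U(\bb)u$ is finite-dimensional. The module $U(\fg)\otimes_{U(\bb)}E$ has a finite filtration whose quotients have infinitesimal characters. Hence $u$ is killed by an ideal of finite codimension in the center $Z(\fg)$ of $U(\fg)$. Only finitely many $\pi$ have a given infinitesimal character, so all but finitely many restrictions of $u$ vanish. If they all vanish then $u=0$, since the copies of the $V_\pi$ span a dense subspace of $C^\infty(\Gamma\backslash G)$.

Conversely, extend an element of $J(V_\pi)_\lambda$ to the smooth vectors, and compose it with the projection onto a copy of $\pi$. We obtain an $M$-finite distribution $u$ which satisfies \eqref{E:def}, and $U(\bb)u$ is finite-dimensional. For each $Z\in\bb$, some monic polynomial in the vector field $Z$ therefore kills $u$. By microlocal ellipticity the wave front set of $u$ annihilates $Z$. Thus $u\in\cR_\lambda$.
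\end{proof}

\begin{lemma}\label{L:embed}
Suppose that $m_\Gamma(\pi)>0$ and $(J(V_\pi)_\lambda\otimes V_\delta)^M\neq0$. Then $V_\pi$ embeds in $I(\sigma,\lambda+\rho+\mu)$ for some $\mu\in L$ with $\re\lambda+\mu\leq0$ on $\fa^+$, and some $\sigma$ contained in $\delta\otimes S(\fn)_\mu$.
\end{lemma}

\begin{proof}
Let $E$ be the $\delta^*$-isotypic part of $J(V_\pi)_\lambda$, and fix $H_0\in\fa^+$. By \eqref{E:cone} we can choose $\mu\in L$, with $\mu(H_0)$ maximal, such that $E'=U(\nb)_{-\mu}E$ is nonzero. Here $U(\nb)_{-\mu}$ is the subspace of weight $-\mu$. Since $E'\subset J(V_\pi)_{\lambda+\mu}$, we have $\re\lambda+\mu\leq0$ on $\fa^+$. The space $E'$ is killed by $\nb$ and is stable under $M$ and $\fa$. So it contains an irreducible $M$-module $\sigma^*$ on which $\fa$ acts by $-(\lambda+\mu)$. As $E'$ is a quotient of $S(\fn)_\mu^*\otimes E$, the representation $\sigma$ occurs in $\delta\otimes S(\fn)_\mu$. Now apply \eqref{E:frob}.
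\end{proof}

When $\re\lambda$ stays in a bounded set, only finitely many pairs $(\mu,\sigma)$ can appear in this lemma. In particular, $n_\delta(\lambda)$ is finite. The next lemma is the usual restriction imposed by unitarity.

\begin{lemma}\label{L:unitary}
Let $\pi$ be irreducible and unitary, and suppose that $V_\pi\subset I(\sigma,\zeta+i\eta)$, with $\zeta,\eta\in\fa^*$. Then $\zeta$ is a linear combination of the restricted roots orthogonal to $\eta$. If $\eta$ is regular, then $\zeta=0$ and $V_\pi=I(\sigma,i\eta)$.
\end{lemma}

\begin{proof}
Being its own Hermitian dual, $V_\pi$ is also a quotient of $I(\sigma,-\zeta+i\eta)$. Comparing infinitesimal characters, we find $x\in W_c$ with $x\eta=\eta$ and $x(\Lambda_\sigma+\zeta)=\Lambda_\sigma-\zeta$. Now $x$ is a product of reflections in roots orthogonal to $\eta$, so $2\zeta$ lies in the span of those roots. Restriction to $\fa$ gives the first assertion, and Bruhat's theorem gives the second.
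\end{proof}

\section{The Band Structure}

Let us call $\xi\in\fh_c^*$ {\it generic} if
\begin{equation}\label{E:generic}
\la\xi,\beta^\vee\ra\notin\Z\qquad\text{for all}\ \beta\in\Delta\setminus\Delta_\fm.
\end{equation}
We say that $\lambda\in\fa_c^*$ is {\it exceptional} for $\delta$ if $\xi_\delta+\lambda$ is not generic. The exceptional $\lambda$ form a locally finite union of complex hyperplanes, and none of them has regular imaginary part.

\begin{theorem}\label{T:bands}
Let $\delta\in\widehat M$ and $\lambda\in\fa_c^*$.
\begin{enumerate}
\item If $\lambda$ is a resonance, there is a $\mu\in L$ such that $\re\lambda+\rho+\mu$ is a linear combination of the restricted roots orthogonal to $\im\lambda$.
\item If $\lambda$ is not exceptional, every generalized resonant state is a resonant state, and differentiation along $\fn$ gives an isomorphism
\begin{equation}\label{E:bands}
\bigoplus_{\mu\in L}\bigoplus_{\sigma\in\widehat M}\Hom_M(\sigma,\delta\otimes S(\fn)_\mu)\otimes\Res^0_\sigma(\lambda+\mu)\longrightarrow\Res_\delta(\lambda).
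\end{equation}
Whenever $\sigma$ occurs in $\delta\otimes S(\fn)_\mu$, the space $\Res^0_\sigma(\lambda+\mu)$ has dimension $m_\Gamma(\sigma,\lambda+\rho+\mu)$. Thus
\begin{equation}\label{E:mult}
n_\delta(\lambda)=\sum_{\mu\in L}\sum_{\sigma\in\widehat M}[\delta\otimes S(\fn)_\mu:\sigma]\;m_\Gamma(\sigma,\lambda+\rho+\mu).
\end{equation}
\end{enumerate}
\end{theorem}

{\it Remarks:}
\begin{enumerate}
\item The numbers $m_\Gamma(\sigma,\nu)$ are spectral data on $Y$. Suppose that $I(\sigma,\nu)$ is irreducible and that $\tau\in\widehat K$ contains $\sigma^*$. Then $(I(\sigma,\nu)\otimes V_\tau)^K$ is an irreducible module for the invariant differential operators on the bundle defined by $\tau$, and it determines $I(\sigma,\nu)$ (\cite{Wa}, \S3.5). Its multiplicity in the sections of that bundle over $Y$ is $m_\Gamma(\sigma,\nu)$.
\item As an $M$-module, $\fn$ embeds in $\fp$. For trivial $\delta$ we can therefore take each $\tau$ inside a symmetric power of $\fp_c$, so that all bands are described by symmetric tensor fields on $Y$. For real hyperbolic manifolds, the decomposition of $S(\fn)_\mu$ into spherical harmonics produces the bands of \cite{DFG}.
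\end{enumerate}

The proof involves no computation with horocyclic operators, which is why $N$ need not be abelian. We use instead the linkage argument familiar from highest weight modules \cite{Ja}. For use in Section 6, we state it over any algebraically closed field $\K\supset\C$, where \eqref{E:generic} still has a meaning.

\begin{lemma}\label{L:verma}
Let $J$ be a module for $\fg\otimes\K$ which is locally $\bb$-finite and has an infinitesimal character. Suppose that its generalized $\fh$-weights lie in $-\xi+\Z\Delta$, with $\xi$ generic. Then $\fa$ acts by scalars on $J^{\nb}$, and the map $U(\fn)\otimes J^{\nb}\to J$ is bijective.
\end{lemma}

\begin{proof}
By Lie's theorem, any nonzero $\bb$-submodule of $J$ contains a lowest weight vector, that is, an $\fh$-eigenvector killed by all negative root vectors. If its weight is $-\xi'$, the infinitesimal character is $-(\xi'+\rho_\fg)$. If $-\xi''$ is a second such weight, then $\xi''+\rho_\fg=x(\xi'+\rho_\fg)$ for some $x\in W_c$, and $x\xi-\xi\in\Z\Delta$. The elements $x$ with the latter property form the group generated by the reflections in those $\beta$ for which $\la\xi,\beta^\vee\ra\in\Z$ (\cite{Ja}, \S1.3). These roots lie in $\Delta_\fm$, so $\xi'$ and $\xi''$ have the same restriction $\lambda_0$ to $\fa$. Note that $\lambda_0$ depends only on $\xi$ and on the infinitesimal character.

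It follows that $J^{\nb}\subset J_{\lambda_0}$. If $0\neq u\in J_\lambda$, then $U(\bb)u$ meets $J_{\lambda_0}$ nontrivially, and so $\lambda\in\lambda_0-L$. Hence $J^{\nb}=J_{\lambda_0}$.

Now consider the natural map
$$
J'=U(\fg)\otimes_{U(\bb)}J^{\nb}=U(\fn)\otimes J^{\nb}\longrightarrow J.
$$
Since $Z(\fg)\subset U(\fm+\fa)+U(\fg)\nb$, the module $J'$ has the same infinitesimal character as $J$. So the kernel and the cokernel satisfy the hypotheses of the lemma, with the same $\lambda_0$. The map is bijective from $J'_{\lambda_0}$ to $J_{\lambda_0}$. The kernel and cokernel therefore have no lowest weight vectors, and must vanish.

It remains to show that $\fa$ acts semisimply on $J^{\nb}$. As an $\fm$-module, $J^{\nb}$ is generated by generalized weight vectors $u$ which are killed by all negative root vectors. Let $-\xi'$ be the weight of such a $u$. Then $\xi'$ is dominant for $\Delta_\fm$ and generic, so $\xi'+\rho_\fg$ is regular for $\Delta$. By Harish-Chandra's isomorphism, the $W_c$-invariant polynomials in the operators $Z-\rho_\fg(Z)$ $(Z\in\fh)$ act on $u$ by scalars. At a regular point the basic invariants have nonzero Jacobian, so they serve as local coordinates. Thus all of $\fh$ acts on $u$ by scalars. Since $\fa$ commutes with $\fm$, the lemma follows.
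\end{proof}

\begin{proof}[Proof of Theorem \ref{T:bands}]
The first assertion follows from Proposition \ref{P:jacquet} and Lemmas \ref{L:embed} and \ref{L:unitary}.

For the second, put $\xi=\xi_\delta+\lambda$, and let $\cR'$ be the sum of the generalized $\fh$-weight spaces of $\cR$ with weights in $-\xi+\Z\Delta$. This is a $(\fg,M)$-submodule, and it contains the $\delta^*$-isotypic part of $\cR_\lambda$. We apply Lemma \ref{L:verma} to its intersection with each summand in Proposition \ref{P:jacquet}. It shows that $\fa$ acts semisimply on $\cR'$ and that $\cR'=U(\fn)\otimes(\cR')^{\nb}$. Identifying $U(\fn)$ with $S(\fn)$ by symmetrization, we get
$$
\Res_\delta(\lambda)=\bigoplus_{\mu\in L}\bigl((\cR')^{\nb}_{\lambda+\mu}\otimes S(\fn)_\mu\otimes V_\delta\bigr)^M.
$$
If $\sigma$ occurs in $\delta\otimes S(\fn)_\mu$, then
\begin{equation}\label{E:class}
\xi_\sigma+\lambda+\mu\in\xi+\Z\Delta.
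\end{equation}
So the whole $\sigma^*$-isotypic part of $\cR_{\lambda+\mu}$ lies in $\cR'$, and \eqref{E:bands} follows. Since $\fa$ acts semisimply on that part, Proposition \ref{P:jacquet} and \eqref{E:frob} give
$$
\dim\Res^0_\sigma(\lambda+\mu)=\sum_\pi m_\Gamma(\pi)\,\dim\Hom_{\fg,K}(V_\pi,I(\sigma,\lambda+\rho+\mu)).
$$
By \eqref{E:class}, $\Lambda_\sigma+\lambda+\rho+\mu$ lies in $\xi+\rho_\fg+\Z\Delta$ and so is generic. The principal series on the right is then irreducible by the theorem of Speh and Vogan, and the sum equals $m_\Gamma(\sigma,\lambda+\rho+\mu)$.
\end{proof}

When $\im\lambda$ is regular, Lemma \ref{L:unitary} leaves at most one value of $\mu$ in \eqref{E:mult}.

\begin{corollary}\label{C:regular}
A resonance with regular imaginary part $\eta$ has the form $-\rho-\mu+i\eta$ with $\mu\in L$. For all $\mu\in L$ and all regular $\eta\in\fa^*$,
$$
n_\delta(-\rho-\mu+i\eta)=\sum_{\sigma\in\widehat M}[\delta\otimes S(\fn)_\mu:\sigma]\;m_\Gamma(\sigma,i\eta).
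$$
\end{corollary}

\section{The Distribution of the Principal Series}

To count resonances with Corollary \ref{C:regular}, we need a Weyl law for each $\sigma$ separately. We call a bounded Borel set $\Omega\subset\fa^*$ {\it admissible} if the $\epsilon$-neighborhood of its boundary has volume $O(\epsilon)$ as $\epsilon\to0$. Summing over the open Weyl chambers $C$, we put
\begin{equation}\label{E:volume}
v(\Omega)=\sum_C\vol\bigl(K\cdot(\Omega\cap C)\bigr)=c_0\int_\Omega\prod_{\alpha\in\Sigma^+}|\la\alpha,\eta\ra|^{m_\alpha}\,d\eta,
\end{equation}
where $c_0>0$ is the constant in the formula for polar coordinates on $\fp$.

\begin{theorem}\label{T:principal}
Let $\sigma\in\widehat M$ and let $\Omega$ be admissible. Then, as $t\to\infty$,
$$
\sum_{\eta\in t\Omega,\ \eta\ \mathrm{regular}}m_\Gamma(\sigma,i\eta)=\dim\sigma\;\frac{\vol(Y)}{(2\pi)^d}\,v(\Omega)\,t^d+O(t^{d-1}).
$$
\end{theorem}

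For trivial $\sigma$ this is a theorem of Duistermaat, Kolk and Varadarajan \cite{DKV}, and in rank one the leading term was found by Miatello and Vargas \cite{MV}. As in \cite{DKV}, we apply the trace formula to kernels of small support, first for a local bound and then for the asymptotics. In place of the spherical transform we use the Euclidean Fourier transform on $\fp$. This is made possible by the following result of Duistermaat (\cite{Du}, Theorem 1.1), which has also served to estimate spherical functions (see, for example, \cite{Li}). Write $g\in\overline N\exp(\mathsf A(g))\,\kappa(g)$ with $\mathsf A(g)\in\fa$ and $\kappa(g)\in K$, and let $Z_\fa$ be the orthogonal projection of $Z\in\fp$ to $\fa$. Then there is a real analytic map $\Psi:\fp\to K$ such that
\begin{equation}\label{E:duist}
\mathsf A\bigl(\exp(\Psi(Z)^{-1}\cdot Z)\bigr)=Z_\fa\qquad(Z\in\fp).
\end{equation}
(Duistermaat uses $G=KAN$. The two Iwasawa projections agree on $\exp\fp$, as one sees by applying $g\mapsto\theta(g)^{-1}$.)

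Differentiating \eqref{E:duist} at $0$ shows that $\Psi(0)\in M$. Replacing $\Psi$ by $\Psi\,\Psi(0)^{-1}$, we may assume that $\Psi(0)=e$. The map $\phi(Z)=\Psi(Z)^{-1}\cdot Z$ preserves norms, and its differential at $0$ is the identity. So it is a diffeomorphism of a small ball $B_\epsilon\subset\fp$ onto itself. We take $\epsilon$ less than the injectivity radius of $Y$, and fix a radial function $\chi\in C_c^\infty(B_\epsilon)$ with $0\leq\chi\leq1$ and $\chi(0)=1$.

Now fix $\tau\in\widehat K$. By a {\it symbol} we mean a bounded, compactly supported Borel function $q:\fp\to\End V_\tau$ such that $q(k\cdot\xi)=\tau(k)q(\xi)\tau(k)^{-1}$. To it we attach
$$
F_q(X)=\frac{\chi(X)}{(2\pi)^d}\int_\fp e^{-i\la\xi,X\ra}q(\xi)\,d\xi,\qquad
\pi(q)=\int_\fp\pi(\exp X)\otimes F_q(X)\,dX,
$$
the latter being an operator on $(\pi\otimes V_\tau)^K$. If we take $L^2(\Gamma\backslash G)$ for $\pi$, we get the operator
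$$
f\mapsto\int_\fp F_q(X)\,f(\,\cdot\,\exp X)\,dX
$$
on sections of a vector bundle over $Y$. In normal coordinates its kernel is $F_q(X)$ divided by the Jacobian of the exponential map. This Jacobian is at least $1$, and equals $1$ at the origin. Computing the trace and the Hilbert--Schmidt norm of this smooth kernel, we obtain
\begin{align}
\sum_\pi m_\Gamma(\pi)\tr\pi(q)&=\frac{\vol(Y)}{(2\pi)^d}\int_\fp\tr q(\xi)\,d\xi,\label{E:trace}\\
\sum_\pi m_\Gamma(\pi)\,\|\pi(q)\|_{HS}^2&\leq\frac{\vol(Y)}{(2\pi)^d}\int_\fp\|q(\xi)\|_{HS}^2\,d\xi.\label{E:hs}
\end{align}
The sums run over the set $\widehat G_\tau$ of irreducible unitary $\pi$ with $(\pi\otimes V_\tau)^K\neq0$.

Suppose that $V_\pi\subset I(\sigma',\nu)$. Evaluation at $e$ identifies $(V_\pi\otimes V_\tau)^K$ with a subspace of $(V_{\sigma'}\otimes V_\tau)^M$. The next lemma computes $\pi(q)$ on this subspace.

\begin{lemma}\label{L:symbol}
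The operator $\pi(q)$ is the restriction of $1\otimes T_q(\nu)$, where $T_q(\nu)\in\End V_\tau$ satisfies, for every $j$,
\begin{equation}\label{E:symbol}
\|T_q(\zeta+i\eta)-q(\eta)\|\leq c_j\int_\fp\frac{\|q(\xi)-q(\eta)\|}{(1+|\xi-\eta|)^j}\,d\xi\qquad(\zeta,\eta\in\fa^*).
\end{equation}
The constant $c_j$ is independent of $q$ and $\eta$, and is uniform for $\zeta$ in bounded sets.
\end{lemma}

\begin{proof}
The $K$-finite matrix coefficients of $\pi$ depend only on $V_\pi$, so we may compute in the principal series. An element $f$ of $(I(\sigma',\nu)\otimes V_\tau)^K$ satisfies $f(g)=e^{(\nu-\rho)(\mathsf A(g))}(1\otimes\tau(\kappa(g))^{-1})f(e)$. Hence the first assertion holds with
$$
T_q(\nu)=\int_\fp e^{(\nu-\rho)(\mathsf A(\exp X))}F_q(X)\,\tau(\kappa(\exp X))^{-1}\,dX.
$$
Substitute $X=\phi(Z)$. By equivariance, $F_q(\phi(Z))=\tau(\Psi(Z))^{-1}F_q(Z)\tau(\Psi(Z))$. So \eqref{E:duist} gives
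$$
T_q(\nu)=\int_{B_\epsilon}e^{\la\nu,Z\ra}\,b(Z)\bigl[F_q(Z)\bigr]\,dZ,
$$
where $b(Z)$ is the linear operator on $\End V_\tau$ defined by
$$
b(Z)[S]=e^{-\la\rho,Z\ra}\,|\det d\phi_Z|\;\tau(\Psi(Z))^{-1}S\,\tau\bigl(\Psi(Z)\,\kappa(\exp\phi(Z))^{-1}\bigr).
$$
The function $b$ is smooth, it does not depend on $q$ or $\nu$, and $b(0)=1$. Inserting the definition of $F_q$, we find that
$$
T_q(\zeta+i\eta)=\int_\fp h_\zeta(\eta-\xi)\bigl[q(\xi)\bigr]\,d\xi,\qquad
h_\zeta(\xi)=\frac1{(2\pi)^d}\int_\fp e^{\la\zeta+i\xi,Z\ra}\chi(Z)\,b(Z)\,dZ.
$$
For bounded $\zeta$ the functions $h_\zeta$ form a bounded set in the Schwartz space. By Fourier inversion $\int h_\zeta=1$, and \eqref{E:symbol} follows.
\end{proof}

To apply this we must bound $\zeta$. Let $\Lambda_\pi\in\fh_c^*$ represent the infinitesimal character of $\pi$. We record a standard consequence of the classification of irreducible representations.

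\begin{lemma}\label{L:bounded}
On a set of irreducible unitary representations, $|\re\Lambda_\pi|$ is bounded if and only if the set is contained in a finite union of sets $\widehat G_\tau$.
\end{lemma}

\begin{proof}
Each $\pi$ is a Langlands quotient of a representation induced from $\omega\otimes\nu_1$ on a standard parabolic subgroup $M_1A_1N_1$, with $\omega$ in the discrete series and $\re\nu_1$ dominant. It contains one of the lowest $K$-types of the induced representation, and these depend only on $\omega$ (\cite{Vo}; \cite{Kn}, Chapters VIII and XV). Since the matrix coefficients of $\pi$ are bounded, $|\re\nu_1|\leq|\rho|$ (\cite{BW}, Chapter IV, \S5). Moreover, $|\re\Lambda_\pi|^2=|\Lambda_\omega|^2+|\re\nu_1|^2$. So both conditions hold if $\omega$ ranges over a finite set. Conversely, each condition confines $\omega$ to a finite set, because only finitely many discrete series have bounded infinitesimal character or contain a given $K\cap M_1$-type.
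\end{proof}

Fix an open chamber $C$. For $\xi\in\fp$, let $\xi^+$ be the point of $\overline C$ on the orbit $K\cdot\xi$. We recall that
\begin{equation}\label{E:lip}
|\xi^+-\eta^+|\leq|\xi-\eta|\qquad(\xi,\eta\in\fp).
\end{equation}
For each $\pi$ we choose an embedding $V_\pi\subset I(\sigma_\pi,\zeta_\pi+i\eta_\pi)$. By Lemma \ref{L:weyl}, $\eta_\pi^+$ is independent of the choice, and by Lemma \ref{L:bounded}, $\zeta_\pi$ is bounded on $\widehat G_\tau$. If $\eta_\pi$ is regular, then $V_\pi=I(\sigma_\pi,i\eta_\pi)$ by Lemma \ref{L:unitary}. In that case we require that $\eta_\pi\in C$, which determines $(\sigma_\pi,\eta_\pi)$. Put
$$
\varpi(\eta)=\prod_{\alpha\in\Sigma^+}(1+|\la\alpha,\eta\ra|)^{m_\alpha}.
$$
Below, $c$ denotes a constant, independent of $\eta$, $\pi$ and $t$, which may change from line to line.

\begin{lemma}\label{L:local}
For every $\eta\in\fa^*$,
$$
\sum_{\pi\in\widehat G_\tau,\ |\eta_\pi^+-\eta|\leq1}m_\Gamma(\pi)\leq c\,\varpi(\eta).
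$$
\end{lemma}

\begin{proof}
Let $q(\xi)$ be the identity if $|\xi^+-\eta|\leq R$, and $0$ otherwise. For each $\pi$ in the sum, \eqref{E:lip} shows that $q=1$ on the ball of radius $R-1$ about $\eta_\pi$. By \eqref{E:symbol} we can fix $R$, independently of $\eta$ and $\pi$, so that $\|T_q(\zeta_\pi+i\eta_\pi)-1\|\leq1/2$. Every eigenvalue of $\pi(q)$ then has modulus at least $1/2$. This statement does not depend on an inner product, and it implies that $\|\pi(q)\|_{HS}\geq1/2$. By \eqref{E:volume}, the support of $q$ has volume at most $c\,\varpi(\eta)$. Now apply \eqref{E:hs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:principal}]
Since $\Omega\cap C$ is again admissible, we may assume that $\Omega\subset C$. Choose $\tau$ containing $\sigma^*$, say with multiplicity $n_0$, and let $P$ be the orthogonal projection of $V_\tau$ onto its $\sigma^*$-isotypic part. The formula
$$
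Q(k\cdot\eta)=\tau(k)P\tau(k)^{-1}\qquad(k\in K,\ \eta\in C)
$$
defines a smooth function on the regular set of $\fp$. We use the symbol $q$ which equals $Q$ on $K\cdot t\Omega$ and vanishes elsewhere. The right hand side of \eqref{E:trace} is then
\begin{equation}\label{E:main}
n_0\,\dim\sigma\;(2\pi)^{-d}\vol(Y)\,v(\Omega)\,t^d.
\end{equation}

Let $r(\eta)$ be the distance from $\eta\in\fa^*$ to the union of the walls, and let $r_t(\eta)$ be its distance to the boundary of $t\Omega$. At $\eta\in C$, the differential of $Q$ vanishes on $\fa$ and sends $[T,\eta]$ to $[\tau(T),P]$, for $T\in\fk$. If $T\perp\fm$, then $|T|\leq c\,|[T,\eta]|/r(\eta)$. Hence $\|dQ_\xi\|\leq c/r(\xi^+)$. We integrate this along the segment from $\eta$ to $\xi$ when $|\xi-\eta|\leq r(\eta)/2$, and otherwise use $\|Q\|\leq1$. The result is
$$
\|Q(\xi)-Q(\eta)\|\leq c\,\frac{1+|\xi-\eta|}{1+r(\eta)}\qquad(\eta\in C,\ \xi\ \text{regular}).
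$$
Also, if exactly one of $\xi^+$ and $\eta^+$ lies in $t\Omega$, then $|\xi-\eta|\geq r_t(\eta^+)$ by \eqref{E:lip}. Thus \eqref{E:symbol} gives, for all $\pi\in\widehat G_\tau$,
$$
\|T_q(\zeta_\pi+i\eta_\pi)-q(\eta_\pi)\|\leq c\,\varepsilon_t(\eta_\pi^+),\qquad
\varepsilon_t(\eta)=\frac1{(1+r_t(\eta))^{d+1}}+\frac{1_{t\Omega}(\eta)}{1+r(\eta)}.
$$
On $(V_{\sigma_\pi}\otimes V_\tau)^M$, the operator $1\otimes q(\eta_\pi)$ is the identity if $\sigma_\pi=\sigma$ and $\eta_\pi\in t\Omega$, and it is zero otherwise. In the first case $(V_\pi\otimes V_\tau)^K$ has dimension $n_0$, and in every case its dimension is at most $\dim\tau$. Consequently
\begin{equation}\label{E:error}
\Bigl|\sum_\pi m_\Gamma(\pi)\tr\pi(q)-n_0\sum_{\eta\in t\Omega}m_\Gamma(\sigma,i\eta)\Bigr|\leq c\sum_{\pi\in\widehat G_\tau}m_\Gamma(\pi)\,\varepsilon_t(\eta_\pi^+).
\end{equation}
By Lemma \ref{L:local}, for $t\geq1$ the last sum is at most a constant times
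$$
\int_{\fa^*}\frac{\varpi(\eta)}{(1+r_t(\eta))^{d+1}}\,d\eta+\int_{|\eta|\leq ct}\frac{\varpi(\eta)}{1+r(\eta)}\,d\eta.
$$
The product $\varpi$ has $d-l$ factors, one of which is at most $c\,(1+r(\eta))$. So the second integral is $O(t^l\,t^{d-l-1})$. As for the first, admissibility allows us to cover the boundary of $t\Omega$ by $O(t^{l-1})$ unit balls, with centers $\eta_k$ of norm $O(t)$. The first integral is then at most
$$
c\sum_k\int_{\fa^*}\frac{(t+|\eta-\eta_k|)^{d-l}}{(1+|\eta-\eta_k|)^{d+1}}\,d\eta=O(t^{l-1}\,t^{d-l}).
$$
Thus \eqref{E:error} is $O(t^{d-1})$, and comparison with \eqref{E:main} proves the theorem.
\end{proof}

\section{The Weyl Law for Resonances}

Fix $\delta\in\widehat M$ and a bounded set $B\subset\fa^*$. We now count the resonances with $\re\lambda\in B$. Those with regular imaginary part are covered by Corollary \ref{C:regular} and Theorem \ref{T:principal}, so let us consider the others.

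\begin{lemma}\label{L:singular}
The sum of $n_\delta(\lambda)$ over all $\lambda$ such that $\re\lambda\in B$, $|\im\lambda|\leq t$, and $\im\lambda$ is singular, is $O(t^{d-2})$.
\end{lemma}

\begin{proof}
Suppose that $\pi$ contributes to $n_\delta(\lambda)$ in Proposition \ref{P:jacquet}, for some $\lambda$ with $\re\lambda\in B$. By Lemma \ref{L:embed}, $V_\pi\subset I(\sigma,\lambda+\rho+\mu)$, where $(\mu,\sigma)$ belongs to a finite set depending only on $B$ and $\delta$. So $\eta_\pi^+=(\im\lambda)^+$, and $|\re\Lambda_\pi|$ is bounded. By Lemma \ref{L:bounded}, $\pi\in\widehat G_\tau$ for one of finitely many $\tau$.

We claim that the total contribution of one copy of $\pi$ is bounded. By \eqref{E:cone} there is a $k$, depending only on $B$, such that $\nb^k$ kills $\cR_\lambda$ whenever $\re\lambda\in B$. The contribution is therefore at most $\dim V_\pi/\nb^kV_\pi$. By Osborne's lemma (\cite{Wa}, 3.7.1), $U(\fg)=U(\nb)\,E\,Z(\fg)\,U(\fk)$ for a fixed finite-dimensional subspace $E$. Hence $V_\pi$ is generated over $U(\nb)$ by at most $\dim E\cdot\dim\tau$ vectors, which proves the claim.

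Finally, the singular points of norm at most $t$ can be covered by $O(t^{l-1})$ unit balls centered on the walls. At each center $\varpi=O(t^{d-l-1})$. The assertion now follows from Lemma \ref{L:local}.
\end{proof}

Since $\sum_\sigma[\delta\otimes S(\fn)_\mu:\sigma]\dim\sigma=\mathcal P(\mu)\dim\delta$, Corollary \ref{C:regular}, Theorem \ref{T:principal} and Lemma \ref{L:singular} combine to give the following result.

\begin{theorem}\label{T:weyl}
Let $\delta\in\widehat M$, let $B\subset\fa^*$ be bounded, and let $\Omega\subset\fa^*$ be admissible. Then, as $t\to\infty$,
$$
\sum_{\substack{\re\lambda\in B\\ \im\lambda\in t\Omega}}n_\delta(\lambda)=\dim\delta\,\Biggl(\sum_{\substack{\mu\in L\\ -\rho-\mu\in B}}\mathcal P(\mu)\Biggr)\frac{\vol(Y)}{(2\pi)^d}\,v(\Omega)\,t^d+O(t^{d-1}).
$$
The resonances which lie on none of the planes $-\rho-\mu+i\fa^*$ contribute $O(t^{d-2})$.
\end{theorem}

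There are no Jordan blocks when $\im\lambda$ is regular, so the theorem also holds if we count only resonant states. When $\Omega$ is the unit ball, $v(\Omega)$ is $|W|$ times the volume of the unit ball of $\fp$. For trivial $\delta$ and $B=\{-\rho\}$, the main term is then the lower bound in Theorem 1.1 of \cite{HWW}.

\section{The Case of Exceptional $\lambda$}

At exceptional parameters, proper submodules of principal series can contribute, and \eqref{E:mult} may fail. It can be restored by replacing multiplicities with Euler characteristics, like those in the dynamical Lefschetz formulas of \cite{Ju} and \cite{De}. Let $h_j(\pi,\sigma,\nu)$ be the multiplicity of $\sigma$ in the generalized $(\nu-\rho)$-weight space of $H_j(\nb,V_\pi)$, and put
$$
e_\Gamma(\sigma,\nu)=\sum_\pi m_\Gamma(\pi)\sum_j(-1)^j\,h_j(\pi,\sigma,\nu).
$$

\begin{proposition}\label{P:euler}
For every $\delta\in\widehat M$ and every $\lambda\in\fa_c^*$,
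$$
n_\delta(\lambda)=\sum_{\mu\in L}\sum_{\sigma\in\widehat M}[\delta\otimes S(\fn)_\mu:\sigma]\;e_\Gamma(\sigma,\lambda+\rho+\mu).
$$
\end{proposition}

\begin{proof}
Let $J=J(V_\pi)$. Since $\nb^*\cong\fn$, the cohomology $H^j(\nb,J)$ is that of a complex with terms $\bigwedge^j\fn\otimes J$. It is dual to $H_j(\nb,V_\pi)$ by \cite{HS}, \S2. We take formal $MA$-characters, and use the fact that $\sum(-1)^j\ch\bigwedge^j\fn$ is the inverse of $\ch S(\fn)$. This gives
$$
\ch J=\ch S(\fn)\cdot\sum_j(-1)^j\ch H_j(\nb,V_\pi)^*.
$$
Now extract the multiplicity of $\delta^*$ in $J_\lambda$ and sum over $\pi$. By \eqref{E:cone} and Lemma \ref{L:embed}, applied to the terms of the complex, only finitely many $\mu$ and $\pi$ take part.
\end{proof}

We do not evaluate $e_\Gamma$ further, since it depends on which non-generic unitary representations occur in $L^2(\Gamma\backslash G)$. The Jordan blocks, however, can be bounded without this information. Let
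$$
W(\lambda)=\{w\in W\mid w(\lambda+\rho)-(\lambda+\rho)\in\Z\Sigma\}.
$$
By \cite{Ja}, \S1.3, this is a reflection group. Its reflections correspond to the indivisible roots $\alpha\in\Sigma^+$ with $\la\lambda+\rho,\alpha^\vee\ra\in\Z$; let $r_\lambda$ be their number. A polynomial on $\fa$ is {\it $W(\lambda)$-harmonic} if it is killed by the constant coefficient operators $\partial(p)$, for all homogeneous $W(\lambda)$-invariant $p\in S(\fa)$ of positive degree. Such a polynomial has degree at most $r_\lambda$ (\cite{St}).

\begin{theorem}\label{T:jordan}
Let $u\in\Res_\delta(\lambda)$. The translate of $u$ by $\exp H$ is a finite sum
$$
e^{-\lambda(H)}\sum_kP_k(H)\,u_k\qquad(H\in\fa),
$$
where $u_k\in\Res_\delta(\lambda)$ and the polynomials $P_k$ are $W(\lambda)$-harmonic. In particular, the Jordan blocks of any $H\in\fa$ on $\Res_\delta(\lambda)$ have size at most $1+r_\lambda$.
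\end{theorem}

\begin{proof}
Put $D_H=H+\lambda(H)$, and let $p\mapsto p(D)$ be the resulting action of $S(\fa)$. The translate in question is $e^{-\lambda(H)}e^{D_H}u$, and $\partial(p)\,e^{D_H}u=e^{D_H}p(D)u$. So we must show that $p(D)=0$ on $\cR_\lambda$ when $p$ is $W(\lambda)$-invariant and homogeneous of positive degree. Since $J$ is exact, each $J(V_\pi)$ is a quotient of some $J(I(\sigma,\nu))$. By Proposition \ref{P:jacquet}, it suffices to treat $J(I(\sigma,\nu))_\lambda$. We do this by deforming $\nu$ in a generic direction, as Jantzen \cite{Ja} does for Verma modules.

Fix a regular $\eta\in\fa^*$ and an indeterminate $s$. Let $I_j=I(V_\sigma\otimes\C[s]/(s^j))$, where $a\in A$ acts by $a^{\nu+s\eta}$. For $k<j$ there is an exact sequence $0\to I_k\to I_j\to I_{j-k}\to0$, whose first map is multiplication by $s^{j-k}$. Applying $J$, we see that $J(I_j)/s^kJ(I_j)=J(I_k)$, and that $\dim J(I_j)_{\lambda'}=j\dim J(I_1)_{\lambda'}$ for every $\lambda'$. Hence
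$$
\mathbf J_{\lambda'}=\varprojlim_jJ(I_j)_{\lambda'}
$$
is a free $\C[[s]]$-module of finite rank, whose reduction modulo $s$ is $J(I(\sigma,\nu))_{\lambda'}$. Let $\K$ be an algebraic closure of $\C((s))$, and put $\mathbf J=\bigoplus_{\lambda'}\mathbf J_{\lambda'}\otimes_{\C[[s]]}\K$. This $\fg$-module is locally $\bb$-finite, and its infinitesimal character is $-(\Lambda_\sigma+\nu+s\eta)$. The eigenvalues of $\ft$ on $\mathbf J$ lie in $\C$, since $J(I_j)_{\lambda'}$ has the same $M$-types for all $j$.

Let $-\xi'$ be the weight of a lowest weight vector of $\mathbf J$. Then $\xi'+\rho_\fg=x(\Lambda_\sigma+\nu+s\eta)$ for some $x\in W_c$. The restriction of $\xi'$ to $\ft$ does not involve $s$, so $x\eta\in\fa^*$. By Lemma \ref{L:weyl}, there is a $w\in W$ such that
$$
\xi'|_\fa=w(\nu+s\eta)-\rho.
$$
Since $w\eta$ is regular, $\xi'$ is generic. Every weight of $\mathbf J$ is congruent to some such $-\xi'$ modulo $\Z\Delta$. We may therefore apply Lemma \ref{L:verma} to each class of weights. It shows that $\fa$ acts semisimply on $\mathbf J$, with eigenvalues of the form $\rho+\mu-w(\nu+s\eta)$, where $\mu\in L$.

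On $\mathbf J_\lambda$ the operators $D_H$ are nilpotent modulo $s$. Their joint eigenvalues are thus of the form $-sw\eta$, where $w\nu\in\lambda+\rho+L$. If $w$ and $w'$ both satisfy this condition, then $w'w^{-1}\in W(\lambda)$, and so $p(w\eta)=p(w'\eta)$. It follows that $p(D)$ acts on $\mathbf J_\lambda$ by the single scalar $(-s)^{\deg p}\,p(w\eta)$. This vanishes modulo $s$, as required.
\end{proof}

The bound is largest when $W(\lambda)=W$, as happens for $\lambda=-\rho$. We finish by showing that it can then be attained. For $n=2$, the next result recovers the Jordan block attached to the Laplace eigenvalue $1/4$ (\cite{FF}, \cite{GHW}).

\begin{theorem}\label{T:sharp}
\begin{enumerate}
\item If $I(1,0)$ occurs in $L^2(\Gamma\backslash G)$, then every regular $H\in\fa$ has a Jordan block of size $1+r_{-\rho}$ on the scalar first band $\Res^0_1(-\rho)$.
\item For each $n\geq2$, there is a torsion-free cocompact lattice in $SL(n,\R)$ for which the scalar resonance $-\rho$ has a Jordan block of size $1+n(n-1)/2$.
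\end{enumerate}
\end{theorem}

\begin{proof}
Let $E$ be the quotient of $S(\fa)$ by the ideal generated by the $W$-invariants without constant term. Let $M$ act trivially on $E$, and let $\exp H$ act through multiplication by $e^H$. The function
$$
f_0(g)=e^{-\rho(\mathsf A(g))}\,e^{\mathsf A(g)}
$$
is a $K$-fixed vector of $I(E)$. The algebra $U(\fg)^K$ acts on it through its Harish-Chandra image $S(\fa)^W$, and hence by the same character as on the $K$-fixed vector of $I(1,0)$. Consider the universal $(\fg,K)$-module generated by a $K$-fixed vector with this character. By \cite{KR}, its $K$-multiplicities are at most those of $I(1,0)$. Since $I(1,0)$ is irreducible \cite{Ko}, the two modules coincide. So there is a homomorphism $I(1,0)\to I(E)$ whose image contains $f_0$.

Evaluation at $e$ now gives an $(\fa,M)$-map from $I(1,0)/\nb I(1,0)$ to $E\otimes\C_{-\rho}$. Its image contains $1$, so it is onto. By Proposition \ref{P:jacquet}, its transpose embeds $(E\otimes\C_{-\rho})^*$ in $\Res_1^0(-\rho)$. Put $r=r_{-\rho}$, and let $P_0$ be the product of the $r$ indivisible positive roots. Then $P_0$ is $W$-harmonic, and $\partial(H)^rP_0=r!\,P_0(H)\neq0$. Thus $H^r\neq0$ in $E$. Together with Theorem \ref{T:jordan}, this proves the first assertion.

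For the second we use the standard construction of automorphic forms of Artin type. Let $F/\mathbb Q$ be a totally real cyclic extension of degree $n$, and let $p_1,p_2$ be distinct primes which are inert in $F$. Let $\psi_k$ be a character of $F_{p_k}^\times$ which is trivial on $p_k$ and on the principal units, and faithful on the multiplicative group of the residue field. Its $n$ Galois conjugates are distinct. By the Grunwald--Wang theorem (\cite{AT}, Chapter X), there is a Hecke character $\psi$ of $F$, of finite order, which has the local components $\psi_1,\psi_2$ and is trivial at the real places.

The automorphic induction $\Pi$ of $\psi$ is a cuspidal representation of $GL(n)$ over $\mathbb Q$, and its local components are the local inductions (\cite{AC}, Chapter 3, and \cite{He}). So $\Pi$ is supercuspidal at $p_1$ and $p_2$, and $\Pi_\infty$ is unitarily induced from the trivial character of the Borel subgroup. Let $\mathbb D$ be the division algebra over $\mathbb Q$ with invariants $1/n$ at $p_1$, $-1/n$ at $p_2$, and $0$ elsewhere. By the Jacquet--Langlands correspondence \cite{Ba}, $\mathbb D^\times$ has an automorphic representation with archimedean component $\Pi_\infty$.

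Take a nonzero smooth $O(n)$-fixed function $f$ in this representation. After a translation by a finite adele, $f$ does not vanish on $GL(n,\R)$. Since $f$ is invariant under $O(n)$ and the real scalars, it does not vanish on $SL(n,\R)$ either. There it is left invariant under a congruence subgroup $\Gamma$ of the group of elements of reduced norm one in $\mathbb D$. This is a cocompact lattice, and we may take it to be torsion-free. The function $f$ generates $I(1,0)$, so the first assertion applies, with $r_{-\rho}=n(n-1)/2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} C. Arends and J. Hilgert, \emph{Spectral correspondences for rank one locally symmetric spaces: the case of exceptional parameters}, J. \'Ec. polytech. Math. {\bf 10} (2023).
\bibitem{AC} J. Arthur and L. Clozel, \emph{Simple Algebras, Base Change, and the Advanced Theory of the Trace Formula}, Princeton University Press (1989).
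\bibitem{AT} E. Artin and J. Tate, \emph{Class Field Theory}, Benjamin, New York (1968).
\bibitem{Ba} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. {\bf 172} (2008), pp. 383--438.
\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups}, 2nd ed., American Mathematical Society (2000).
\bibitem{Ca} W. Casselman, \emph{Canonical extensions of Harish-Chandra modules to representations of $G$}, Canad. J. Math. {\bf 41} (1989), pp. 385--438.
\bibitem{De} A. Deitmar, \emph{A higher rank Lefschetz formula}, J. Fixed Point Theory Appl. {\bf 2} (2007), pp. 1--40.
\bibitem{Du} J. J. Duistermaat, \emph{On the similarity between the Iwasawa projection and the diagonal part}, M\'em. Soc. Math. France {\bf 15} (1984), pp. 129--138.
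\bibitem{DKV} J. J. Duistermaat, J. A. C. Kolk and V. S. Varadarajan, \emph{Spectra of compact locally symmetric manifolds of negative curvature}, Invent. Math. {\bf 52} (1979), pp. 27--93.
\bibitem{DFG} S. Dyatlov, F. Faure and C. Guillarmou, \emph{Power spectrum of the geodesic flow on hyperbolic manifolds}, Anal. PDE {\bf 8} (2015), pp. 923--1000.
\bibitem{FF} L. Flaminio and G. Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. {\bf 119} (2003), pp. 465--526.
\bibitem{GGHW} Y. Guedes Bonthonneau, C. Guillarmou, J. Hilgert and T. Weich, \emph{Ruelle--Taylor resonances of Anosov actions}, arXiv:2007.14275.
\bibitem{GHW} C. Guillarmou, J. Hilgert and T. Weich, \emph{High frequency limits for invariant Ruelle densities}, Ann. H. Lebesgue {\bf 4} (2021), pp. 81--119.
\bibitem{HS} H. Hecht and W. Schmid, \emph{Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules}, Acta Math. {\bf 151} (1983), pp. 49--151.
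\bibitem{He} G. Henniart, \emph{Induction automorphe globale pour les corps de nombres}, Bull. Soc. Math. France {\bf 140} (2012), pp. 1--17.
\bibitem{Hi} J. Hilgert, \emph{Quantum-classical correspondences for locally symmetric spaces}, arXiv:2303.00578.
\bibitem{HWW} J. Hilgert, T. Weich and L. L. Wolf, \emph{Higher rank quantum-classical correspondence}, Anal. PDE {\bf 16} (2023); arXiv:2103.05667.
\bibitem{Ja} J. C. Jantzen, \emph{Moduln mit einem h\"ochsten Gewicht}, Lecture Notes in Math. {\bf 750}, Springer (1979).
\bibitem{Ju} A. Juhl, \emph{Cohomological Theory of Dynamical Zeta Functions}, Birkh\"auser (2001).
\bibitem{Kn} A. W. Knapp, \emph{Representation Theory of Semisimple Groups}, Princeton University Press (1986).
\bibitem{Kn2} A. W. Knapp, \emph{Lie Groups Beyond an Introduction}, 2nd ed., Birkh\"auser (2002).
\bibitem{Ko} B. Kostant, \emph{On the existence and irreducibility of certain series of representations}, Bull. Amer. Math. Soc. {\bf 75} (1969), pp. 627--642.
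\bibitem{KR} B. Kostant and S. Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. {\bf 93} (1971), pp. 753--809.
\bibitem{KW} B. K\"uster and T. Weich, \emph{Quantum-classical correspondence on associated vector bundles over locally symmetric spaces}, Int. Math. Res. Not. (2021); arXiv:1710.04625.
\bibitem{Li} X. Li, \emph{An estimate for spherical functions on $SL(3,\mathbb R)$}, arXiv:1910.01048.
\bibitem{MV} R. J. Miatello and J. A. Vargas, \emph{On the distribution of the principal series in $L^2(\Gamma\backslash G)$}, Trans. Amer. Math. Soc. {\bf 279} (1983), pp. 63--75.
\bibitem{SV} B. Speh and D. A. Vogan, \emph{Reducibility of generalized principal series representations}, Acta Math. {\bf 145} (1980), pp. 227--299.
\bibitem{St} R. Steinberg, \emph{Differential equations invariant under finite reflection groups}, Trans. Amer. Math. Soc. {\bf 112} (1964), pp. 392--400.
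\bibitem{Vo} D. A. Vogan, \emph{The algebraic structure of the representations of semisimple Lie groups I}, Ann. of Math. {\bf 109} (1979), pp. 1--60.
\bibitem{Wa} N. R. Wallach, \emph{Real Reductive Groups I, II}, Academic Press (1988, 1992).
\end{thebibliography}

\end{document}
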